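\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\overline{\mathrm{H}}}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Riesz Transforms on Amenable Periodic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a normal covering of a closed Riemannian manifold, or a Cayley graph, with group $\Gamma$. The Riesz transform of $M$ is known to be bounded on $L^p$ for all $1<p<\infty$ if $\Gamma$ is nonamenable or has polynomial growth. We show that in general it can be unbounded for every $p>2$. This happens when $\Gamma=\Z\wr\Z$, and on the universal cover of a certain closed $4$-manifold, whatever the metric. The obstruction comes from comparing the Hodge norm of a harmonic $1$-form on an intermediate covering with its $L^p$-norms. We also give an amenable Cayley graph of exponential growth whose Riesz transform is bounded for all $1<p<\infty$.
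\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold of infinite volume, with Laplacian $\triangle=d^*d$ on functions. The Riesz transform $d\triangle^{-1/2}$ maps $L^2(M)$ isometrically into the square-integrable $1$-forms. Strichartz \cite{St} asked when it is also bounded on $L^p$. It is bounded for all $1<p<\infty$ if $M$ has nonnegative Ricci curvature \cite{Ba}. On the other hand, it is unbounded for $p\ge n$ on the connected sum of two copies of $\R^n$, $n\ge3$ \cite{CD,CCH}, and for all $p>2$ on manifolds modelled on the Vicsek fractal \cite{CCFR}. These counterexamples are far from homogeneous, and they rely on special necks in $M$.

This raises the question of whether the Riesz transform is always bounded when a discrete group $\Gamma$ acts cocompactly on $M$. The answer is known to be positive in two cases. If $\Gamma$ has polynomial growth, it is a result of Alexopoulos \cite{Al} for Cayley graphs and of Dungey \cite{Du} for manifolds. If $\Gamma$ is nonamenable then $\triangle$ has a spectral gap \cite{Br}, and boundedness follows from Bakry's local estimate; see \cite{ACDH}. There remain the amenable groups of superpolynomial growth. To the best of my knowledge, the question for $p>2$ has been open for this class. We show that the answer is negative, and that both behaviors occur within the class.

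We treat manifolds and graphs together.

\begin{definition}
Let $\Gamma$ be an infinite finitely generated group. A $\Gamma$-periodic space $M$ is either a connected normal covering of a closed Riemannian manifold $X$ with deck group $\Gamma$, or the Cayley graph of $\Gamma$ for a finite symmetric generating set $S$.
\end{definition}

On a Cayley graph we use the counting measure. A $1$-form is an antisymmetric function $\alpha$ of oriented edges, with $|\alpha|^2(m)=\frac12\sum_{s\in S}|\alpha(m,ms)|^2$. We put $df(m,ms)=f(ms)-f(m)$, so that $\triangle f(m)=\sum_s(f(m)-f(ms))$.

Given $2<p<\infty$, let $q$ be the conjugate exponent. Consider the following statements, in which $f$ is complex-valued, smooth and compactly supported:
\begin{align}
\|d\triangle^{-1/2}f\|_p&\le C\,\|f\|_p, \tag{$R_p$}\\
\|de^{-t\triangle}f\|_p&\le C\,t^{-1/2}\,\|f\|_p\quad\text{for all }t>0, \tag{$G_p$}\\
\|\triangle^{1/2}f\|_q&\le C\,\|df\|_q. \tag{$RR_q$}
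\end{align}
The first implies the second by analyticity of the heat semigroup, and it implies the third by duality; see \cite{ACDH}.

If $\Gamma$ acts on a set $D$, a cocycle is a map $b:\Gamma\to\ell^2(D;\R)$ with $b(gg')=b(g)+g\,b(g')$. The reduced cohomology $\HH^1(\Gamma;\ell^2(D))$ is nonzero if some cocycle is not a pointwise limit of coboundaries $g\mapsto gv-v$.

\begin{proposition}\label{p1}
Suppose that $\Gamma$ is amenable and that $\HH^1(\Gamma;\ell^2(\Gamma/H))\ne0$ for some subgroup $H$ of infinite index. Then on every $\Gamma$-periodic space, and for every $p>2$, each of $(R_p)$, $(G_p)$ and $(RR_q)$ fails.
\end{proposition}

\noindent{\bf Examples :}

\noindent 1. Let a finitely generated amenable group $G$ act transitively on an infinite set $D$. Put $\Gamma=\Z\wr_DG=(\bigoplus_D\Z)\rtimes G$ and $b(v,g)=v$. Every coboundary vanishes on $\bigoplus_D\Z$, since this subgroup acts trivially on $D$, but $b$ does not. So Proposition \ref{p1} applies. In particular it applies to $\Z\wr\Z$. Pulling back $b$, it also applies to any finitely generated amenable group that maps onto $\Z\wr\Z$, such as a nonabelian free solvable group of finite rank.

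\smallskip
\noindent 2. In Example 1, take $D$ to be three copies of $\mathbb N$, and $G$ to be Houghton's group of permutations of $D$ that are eventually translations on each copy. Then $G$ is (locally finite)-by-$\Z^2$, hence amenable, and it is finitely presented \cite{Bw}. It is doubly transitive, with point stabilizers isomorphic to $G$. By \cite{Co}, $\Z\wr_DG$ is finitely presented if $G$ is finitely presented, has finitely generated stabilizers, and has finitely many orbits on $D\times D$. So $\Gamma$ is the fundamental group of a closed manifold $X$ of any given dimension $n\ge4$. {\em For every Riemannian metric on $X$, the Riesz transform of the universal cover is unbounded on $L^p$ for all $p>2$.}

\smallskip
\noindent 3. Let $\Gamma=A\wr G$, where $A$ and $G$ are finitely generated and amenable, $A\neq1$, and $G$ is transient. It acts transitively on $D=A\times G$ by $(\xi,g)(a,x)=(\xi(gx)a,gx)$. If $w$ is the characteristic function of $\{1\}\times G$ then $b(\gamma)=\gamma w-w$ is a nonzero cocycle with finitely supported values, which vanishes on $G$. Suppose that $b(\gamma)=\lim(\gamma v_n-v_n)$. Then the Dirichlet energy of $v_n$ on each copy of $G$ tends to zero. By transience $v_n\to0$ pointwise, so $b=0$. This contradiction shows that Proposition \ref{p1} applies.

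\smallskip
The method comes from Lott's paper \cite{Lo} on heat diffusion on $\Z^k$-periodic manifolds. He twists the Laplacian of a compact manifold by $\theta\omega$, with $\omega$ a harmonic $1$-form. He shows that the bottom eigenvalue is asymptotic to $\theta^2$ times the squared Hodge norm of $\omega$, divided by the volume, and that this governs the diffusion when $\theta\sim t^{-1/2}$. Our observation is that the gradient of the corresponding eigenfunction is asymptotic to $i\theta\omega$. Thus $\triangle^{1/2}$ sees the $L^2$-norm of $\omega$, whereas $d$ sees its $L^p$-norm. For finite coverings this gives a quantitative restriction.

\begin{proposition}\label{p2}
Let $\Gamma$ be amenable, and let $M$ be a $\Gamma$-periodic manifold satisfying $(G_p)$. There is a constant $C'$ with the following property. Let $\Gamma'\subset\Gamma$ have finite index, and let $\omega$ be a real harmonic $1$-form on $X'=\Gamma'\backslash M$ whose pullback to $M$ is exact. Then
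\begin{equation}\label{rh}
\left(\frac1{\vol X'}\int_{X'}|\omega|^p\right)^{1/p}\le C'\left(\frac1{\vol X'}\int_{X'}|\omega|^2\right)^{1/2}.
\end{equation}
Furthermore, $\dim\Hom(\Gamma',\R)\le C'\,[\Gamma:\Gamma']^{2/p}$.
\end{proposition}

For instance, $\Z\wr\Z$ has a subgroup of index $N$ with first Betti number $N+1$, which already rules out $(G_p)$. Example 2 calls for infinite coverings. In the proof of Proposition \ref{p1} we therefore replace $\omega$ by a sparse random sum of translates of an $L^2$-harmonic form.

For lamplighter groups with finite lamps, the behavior depends on the dimension. When $k=1$ we place the lamps at the half-integers, and take $S$ to consist of the elements $(a\delta_{1/2},1)$, $a\in A$, and their inverses. The resulting Cayley graph of $A\wr\Z$ is called the Diestel--Leader graph.

\begin{proposition}\label{p3}
Let $A$ be a nontrivial finite abelian group and put $\Gamma=A\wr\Z^k$.
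\begin{enumerate}
\item[(a)] If $k\ge2$ then $(R_p)$, $(G_p)$ and $(RR_q)$ fail on every $\Gamma$-periodic space, for every $p>2$.
\item[(b)] If $k\ge3$ and $p>2$ then on every $\Gamma$-periodic space, $\|de^{-t\triangle}\|_{p\to p}$ is comparable to $t^{-1/p}$ for $t\ge1$.
\item[(c)] If $k=1$ then the Riesz transform of the Diestel--Leader graph is bounded on $L^p$ for all $1<p<\infty$.
\end{enumerate}
\end{proposition}

The upper bound in (b) holds on any periodic space, so the decay in (b) is the slowest possible.

Several other ingredients have earlier sources. Cutting off by F{\o}lner sets is the transference principle of \cite{CW}. Evaluating a cocycle along a random walk is a technique of Naor and Peres \cite{NP}. The decay of correlations in Lemma \ref{l4} is in the spirit of Ozawa's work on harmonic cocycles \cite{Oz}. The decomposition of the lamplighter Laplacian used for (c) is due, on $L^2$, to Grigorchuk--\.Zuk \cite{GZ} and Dicks--Schick \cite{DS}.

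We do not classify the amenable groups for which $(R_p)$ holds. By a theorem of Shalom \cite{Sh}, the hypothesis of Proposition \ref{p1} is never satisfied by a polycyclic group, so a natural next case is a lattice in $\mathrm{Sol}$. I also do not know whether (c) holds for all generating sets.

\section{Proof of Proposition \ref{p1}}

We begin with some notation. In the manifold case, rescale so that $\vol X=1$. Let $\F\subset M$ be a relatively compact fundamental domain, and call its translates tiles. Choose $\chi\in C_c^\infty(M)$ with $\chi\ge0$ and $\sum_g\chi(g^{-1}m)=1$. For a Cayley graph, take $\F=\{1\}$ and $\chi=\delta_1$. Let $K_t(m,m')$ be the heat kernel; by cocompactness, $\int_MK_t(m,m')\,dm'=1$. Let $B_t$ be the Markov process with generator $-\triangle$, with $B_0$ uniformly distributed in $\F$. Modulo $\Gamma$, each $B_t$ is uniformly distributed.

Since $\Gamma$ is amenable, there are finite sets $F_n\subset\Gamma$ with $|F_n\gamma\setminus F_n|=o(|F_n|)$ for each $\gamma\in\Gamma$. Put $\phi_n(m)=\sum_{g\in F_n}\chi(g^{-1}m)$. Then

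\noindent 1. $0\le\phi_n\le1$, and $d\phi_n$ and $\triangle\phi_n$ are uniformly bounded.

\noindent 2. The support of $\phi_n$ meets $(1+o(1))|F_n|$ tiles, and that of $d\phi_n$ meets $o(|F_n|)$ tiles.

\noindent 3. Given $R>0$, for all but $o(|F_n|)$ elements $g\in F_n$ we have $\phi_n=1$ on the $R$-neighborhood of $g\F$.

Let $\Psi(t)$ be a function such that for all $f\in C_c^\infty(M)$ and $t>0$,
\begin{equation}\label{psi}
\langle(1-e^{-t\triangle})f,f\rangle\le\Psi(t)\,\|df\|_q\,\|f\|_p.
\end{equation}
The left-hand side equals $\int_0^t\langle df,de^{-s\triangle}f\rangle\,ds$, so we can always take
\begin{equation}\label{psi2}
\Psi(t)=\int_0^t\|de^{-s\triangle}\|_{p\to p}\,ds.
\end{equation}
As $1-e^{-y}\le\sqrt y$, the left-hand side is also at most $\sqrt t\,\|\triangle^{1/2}f\|_q\|f\|_p$. Hence each of $(R_p)$, $(G_p)$ and $(RR_q)$ implies (\ref{psi}) with $\Psi(t)=C\sqrt t$. This is the inequality that we shall contradict.

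\begin{lemma}\label{l1}
Let $h$ be a random smooth real function on $M$, independent of $B$, such that the law of $dh$ is $\Gamma$-invariant. Put $\|dh\|_{(q)}=(\E\int_\F|dh|^q)^{1/q}$. Then
\begin{equation}
\E\left[1-\cos\bigl(h(B_t)-h(B_0)\bigr)\right]\le\Psi(t)\,\|dh\|_{(q)}.
\end{equation}
\end{lemma}

\begin{proof}
Apply (\ref{psi}) to $f=\phi_ne^{ih}$ and take expectations. We have
\[
\langle(1-e^{-t\triangle})f,f\rangle=\frac12\iint K_t(m,m')\,|f(m)-f(m')|^2\,dm'\,dm.
\]
Keep only the pairs with $d(m,m')\le R$ and $m\in g\F$, for $g$ as in property 3. The law of the increments of $h$ is $\Gamma$-invariant. So the expectation is at least
\[
(1+o(1))\,|F_n|\int_\F\int_{d(m,m')\le R}K_t(m,m')\,\E\bigl[1-\cos(h(m')-h(m))\bigr]\,dm'\,dm.
\]
On the other side, $|df|\le\phi_n|dh|+|d\phi_n|$. Properties 1 and 2, with Jensen's inequality, give
\[
\E\|df\|_q\le\bigl(\|dh\|_{(q)}+o(1)\bigr)|F_n|^{1/q},\qquad\|f\|_p\le(1+o(1))|F_n|^{1/p}.
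\]
Divide by $|F_n|$, let $n\to\infty$, and then let $R\to\infty$.
\end{proof}

Put $D=\Gamma/H$, let $o\in D$ be the identity coset, and put $Y=H\backslash M$.

\begin{lemma}\label{l2}
There is a harmonic function $h_o$ on $M$ whose differential is the pullback of a nonzero $L^2$ $1$-form $\omega$ on $Y$.
\end{lemma}

\begin{proof}
Let $b$ be a cocycle which is not a limit of coboundaries. The map $\beta:M\to\ell^2(D)$ given by $\beta(m)=\sum_g\chi(g^{-1}m)\,b(g)$ is smooth and satisfies $\beta(gm)=b(g)+g\beta(m)$. Its components therefore satisfy $d\beta_{go}=(g^{-1})^*d\beta_o$. In particular $d\beta_o$ descends to a $1$-form $\eta$ on $Y$, and
\[
\|\eta\|^2_{L^2(Y)}=\int_\F\sum_{x\in D}|d\beta_x|^2<\infty.
\]
Let $\omega$ be the component of $\eta$ orthogonal to $dC_c^\infty(Y)$. Then $d^*\omega=0$ and $\omega=\lim(\eta-du_n)$ with $u_n\in C_c^\infty(Y)$. By the local Poincar\'e inequality, after subtracting constants the functions $\beta_o-u_n$ converge in $H^1_{loc}(M)$ to a primitive $h_o$ of $\omega$. It is harmonic.

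Suppose that $\omega=0$. Define $U_n:M\to\ell^2(D)$ by $(U_n)_{go}(m)=u_n(g^{-1}m)$. Then $U_n(gm)=gU_n(m)$, and $d(\beta-U_n)\to0$ in $L^2$ on each tile. If $v_n=\int_\F(\beta-U_n)$ then $\int_{g\F}(\beta-U_n)=b(g)+gv_n$. The Poincar\'e inequality on a connected compact domain containing $\F\cup g\F$ gives $b(g)+gv_n-v_n\to0$. This contradicts the choice of $b$.
\end{proof}

For $x=go\in D$ put $\omega_x=(g^{-1})^*dh_o$. Let $h_x$ be the primitive of $\omega_x$ that vanishes at a fixed basepoint. The group $\Gamma$ permutes the forms $\omega_x$, and
\begin{equation}\label{sigma}
\sigma^2:=\|\omega\|^2_{L^2(Y)}=\int_\F\sum_x|\omega_x|^2>0.
\end{equation}
By interior elliptic estimates, $\sum_x\sup_L(|h_x|^2+|\omega_x|^2)<\infty$ for each compact set $L\subset M$. In particular the $\Gamma$-invariant function $\sum_x|\omega_x|^2$ is bounded by some constant $\kappa$.

Given $0<\rho<1$, let $\{\epsilon_x\}_{x\in D}$ be independent random variables which equal $\pm1$ with probability $\rho/2$ each, and vanish otherwise. Put
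\begin{equation}
h=\sum_{x\in D}\epsilon_xh_x.
\end{equation}
The series converges in mean square in $L^2_{loc}(M)$. Hence $h$ is almost surely harmonic, with $dh=\sum\epsilon_x\omega_x$. The law of $dh$ is $\Gamma$-invariant and $\|dh\|_{(2)}=\sigma\sqrt\rho$.

\begin{lemma}\label{l3}
As $\rho\to0$, we have $\|dh\|_{(q)}=o(\sqrt\rho)$.
\end{lemma}

\begin{proof}
Given $\delta>0$, choose a finite set $D_0\subset D$ with $\int_\F\sum_{x\notin D_0}|\omega_x|^2\le\delta^2$. Estimate the terms with $x\in D_0$ one at a time, and estimate the rest in $L^2$. This gives
\[
\|dh\|_{(q)}\le|D_0|\,\sqrt\kappa\,\rho^{1/q}+\delta\sqrt\rho.
\]
Since $q<2$, the lemma follows.
\end{proof}

Put $Z_t=h(B_t)-h(B_0)$. The quantity $\E\,e^{i\theta Z_t}$ is an averaged matrix element of the heat semigroup twisted by $\theta\,dh$. The next lemma takes the place of the eigenvalue expansion in \cite{Lo}. It implies that on the scale $\theta\sim t^{-1/2}$, this quantity is controlled by the Hodge norm $\sigma\sqrt\rho$.

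\begin{lemma}\label{l4}
We have $\E Z_t^2=2\rho\sigma^2t$. There is a universal constant $c_0$ such that for each fixed $\rho$,
\begin{equation}
\limsup_{t\to\infty}\;t^{-2}\,\E Z_t^4\le c_0\,\kappa^2\rho^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $W=|dh|^2$. Given $h$, the process $Z_t$ is a local martingale with predictable quadratic variation $\langle Z\rangle_t=2\int_0^tW(B_s)\,ds$. By (\ref{sigma}), $\E\,W(B_s)=\rho\sigma^2$. This proves the first claim.

On a manifold, the Burkholder--Davis--Gundy inequality bounds $\E Z_t^4$ by a universal multiple of $\E\langle Z\rangle_t^2$. On a graph, it bounds $\E Z_t^4$ by a multiple of $\E[Z]_t^2$, where $[Z]_t$ is the sum of the squared jumps. In that case $[Z]-\langle Z\rangle$ is a martingale whose second moment at time $t$ is at most $4\,\E\int_0^tW(B_s)^2\,ds$. In either case,
\begin{equation}\label{bdg}
\E Z_t^4\le c_1\,\E\left(\int_0^tW(B_s)\,ds\right)^2+c_1\,\E\int_0^tW(B_s)^2\,ds
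\end{equation}
with $c_1$ universal.

Expand $W(m)W(m')$ and average over the $\epsilon_x$. The terms in which all four indices agree have weight $\rho$. The terms in which they form two distinct pairs have weight $\rho^2$, and the others vanish. By the Cauchy--Schwarz inequality,
\begin{equation}\label{four}
\E\,W(m)W(m')\le\rho\sum_x|\omega_x(m)|^2|\omega_x(m')|^2+3\rho^2\kappa^2.
\end{equation}
In particular the last term of (\ref{bdg}) is $O(t)$.

The function $w=|\omega|^2$ on $Y$ is bounded and integrable, so it lies in $L^2(Y)$. Unfolding the sum over $x$ gives
\[
\E\sum_x|\omega_x(B_s)|^2|\omega_x(B_u)|^2=\langle w,e^{-|s-u|\triangle_Y}w\rangle_{L^2(Y)}.
\]
As $Y$ is complete, connected and of infinite volume, $\triangle_Y$ has no $L^2$-kernel. So the right-hand side tends to zero as $|s-u|\to\infty$, and its integral over $(s,u)\in[0,t]^2$ is $o(t^2)$. Inserting (\ref{four}) into (\ref{bdg}) proves the second claim, with $c_0=3c_1$.
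\end{proof}

Now suppose that (\ref{psi}) holds with $\Psi(t)=C\sqrt t$. Put $a=12\sigma^2/(c_0\kappa^2)$, which does not depend on $\rho$, and put $\theta=\sqrt{a/(\rho t)}$. Since $1-\cos y\ge y^2/2-y^4/24$, Lemma \ref{l4} gives
\[
\liminf_{t\to\infty}\E[1-\cos\theta Z_t]\ge a\sigma^2-\frac{c_0\kappa^2a^2}{24}=\frac{a\sigma^2}2.
\]
On the other hand, applying Lemma \ref{l1} to $\theta h$ gives
\[
\E[1-\cos\theta Z_t]\le C\sqrt a\;\rho^{-1/2}\,\|dh\|_{(q)}.
\]
By Lemma \ref{l3}, the right-hand side tends to zero with $\rho$. This contradiction proves Proposition \ref{p1}.

\section{Proof of Proposition \ref{p2}}

Let $|\cdot|_r$ denote the $L^r$-norm on $X'$ for the normalized measure. We may assume that $\omega\ne0$. Write $\omega=dh$ on $M$. Following \cite{Lo}, consider the operators
\begin{equation}
\triangle(\theta)=(d+i\theta\omega)^*(d+i\theta\omega)=\triangle-2i\theta\langle\omega,d\,\cdot\,\rangle+\theta^2|\omega|^2
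\end{equation}
on $X'$. Zero is a simple eigenvalue of $\triangle(0)$. By analytic perturbation theory \cite[Chapter XII]{RS} and elliptic regularity, it continues to an eigenvalue $\lambda(\theta)$ with an eigenfunction $u_\theta$ of mean one, which is analytic in $\theta$ with values in $C^1(X')$. We have $u_0=1$ and $\triangle'(0)1=0$, so $u_\theta=1+O(\theta^2)$. Integrating the eigenvalue equation over $X'$ and using $d^*\omega=0$ gives
\begin{equation}\label{lam}
\lambda(\theta)=\theta^2\,|\omega|_2^2+O(\theta^4).
\end{equation}
The function $\psi=e^{i\theta h}u_\theta$ on $M$ satisfies $\triangle\psi=\lambda(\theta)\psi$. The functions $|\psi|$ and $|d\psi|$ descend to $X'$, and
\begin{equation}\label{grad}
|\psi|=1+O(\theta^2),\qquad|d\psi|=|\theta|\,|\omega|+O(\theta^2).
\end{equation}

For $f\in C_c^\infty(M)$ we have $f=e^{-t\triangle}f+\int_0^te^{-s\triangle}\triangle f\,ds$. So $(G_p)$ implies
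\[
\|df\|_p\le C\left(t^{-1/2}\|f\|_p+2t^{1/2}\|\triangle f\|_p\right).
\]
Take $f=\phi_n\psi$, with $\phi_n$ constructed as in Section 2 for the amenable group $\Gamma'$. The terms involving derivatives of $\phi_n$ are bounded, and are supported on $o(|F_n|)$ tiles. Dividing by $|F_n|^{1/p}$, letting $n\to\infty$ and taking $t=1/\lambda(\theta)$, we obtain
\[
|d\psi|_p\le3C\sqrt{\lambda(\theta)}\;|\psi|_p.
\]
Divide by $|\theta|$ and let $\theta\to0$. By (\ref{lam}) and (\ref{grad}), $|\omega|_p\le3C|\omega|_2$, which is (\ref{rh}).

The harmonic $1$-forms on $X'$ with exact pullback form a space of dimension $r=\dim\Hom(\Gamma',\R)$. Assume that $r>0$, and let $\{\omega_j\}$ be a basis which is orthonormal for $|\cdot|_2$. The function $\sum|\omega_j|^2$ has mean $r$. So there are a point $m\in X'$ and a unit vector $e\in T_mX'$ with $\sum\omega_j(e)^2\ge r/\dim X$. Normalizing $\sum\omega_j(e)\,\omega_j$ gives a form $\omega$ with $|\omega|_2=1$ and $|\omega(m)|^2\ge r/\dim X$. An interior elliptic estimate on a ball of fixed small radius gives
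\[
|\omega(m)|^p\le C_1\int_{X'}|\omega|^p\le C_1\,(3C)^p\,\vol X',
\]
where $C_1$ depends only on $X$ and $p$. Since $\vol X'=[\Gamma:\Gamma']\vol X$, Proposition \ref{p2} follows.

\section{Proof of Proposition \ref{p3}}

We first prove (a) and (b). Constants will be independent of the large integer $N$. The group $\Gamma$ acts transitively on $V=A\times(\Z/N)^k$ by
\[
(\xi,v)(a,x)=\Bigl(a+\sum_{y\equiv x+v\ (\mathrm{mod}\ N)}\xi(y),\;x+v\Bigr).
\]
Take as generators the unit translations and the lamps at the origin. The Schreier graph $V$ then consists of $|A|$ discrete tori, joined to each other at their origins. Let $\Gamma'$ be the stabilizer of a point $e_0\in V$ and put $X'=\Gamma'\backslash M$. The tile $\Gamma'g\F$ of $X'$ corresponds to the vertex $g^{-1}e_0$.

Put $r_N=\log N$ if $k=2$, and $r_N=1$ if $k\ge3$.

\begin{lemma}\label{l5}
The first positive eigenvalue $\lambda_1$ of $X'$ satisfies $\lambda_1^{-1}\le CN^kr_N$.
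\end{lemma}

\begin{proof}
Given a function $u$ on $X'$, let $\bar u$ be the function on $V$ given by its averages over tiles. Local Poincar\'e inequalities give
\[
\|u-\bar u\|_2^2+\sum_{e\sim e'}|\bar u(e)-\bar u(e')|^2\le C\|du\|_2^2.
\]
By Fourier expansion and the Cauchy--Schwarz inequality, the squared oscillation of a function on $(\Z/N)^k$ is at most its Dirichlet energy times
\[
CN^{-k}\sum_{0<|j|_\infty\le N/2}N^2|j|^{-2}\le Cr_N.
\]
The tori are joined by edges, so the squared oscillation of $\bar u$ on $V$ is at most $Cr_N\|du\|_2^2$. As $|V|=|A|N^k$, the lemma follows.
\end{proof}

Let $T=\{0\}\times(\Z/N)^k$ be one of the tori. Define a function on $X'$ by
\[
h(m)=\pi\sum_{g\,:\,g^{-1}e_0\in T}\chi(g^{-1}m).
\]
A fixed element of $\Gamma$ changes the first coordinate of only $O(1)$ points of $V$. Hence $dh$ is bounded and is supported on $O(1)$ tiles of $X'$. Off these tiles, $f=e^{ih}$ equals $-1$ over $T$ and $1$ elsewhere. So the variance of $f$ for the normalized measure tends to $4(|A|-1)/|A|^2>0$.

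Apply Lemma \ref{l1} to $h\circ g$, where the coset $\Gamma'g$ is chosen uniformly at random. The left-hand side is $\langle(1-e^{-t\triangle})f,f\rangle_{X'}/\vol X'$, which is bounded below by a positive constant when $t\ge\lambda_1^{-1}$. The right-hand side is at most $C\Psi(t)N^{-k/q}$. By Lemma \ref{l5},
\begin{equation}\label{low}
\Psi(t)\ge cN^{k/q}\qquad\text{for }t\ge CN^kr_N.
\end{equation}
As $q<2$, this is incompatible with $\Psi(t)=O(\sqrt t)$. This proves (a).

For (b), put $\nu(s)=\|de^{-s\triangle}\|_{p\to p}$, a nonincreasing function. The $L^2$-operator norm of $de^{-s\triangle}$ is at most $s^{-1/2}$. Its $L^\infty$-operator norm is at most $C\max(1,s^{-1/2})$; this is immediate on a graph, and on a manifold it follows from the lower bound on the Ricci curvature \cite{Ba}. By interpolation, $\nu(s)\le Cs^{-1/p}$ for $s\ge1$ and $\nu(s)\le Cs^{-1/2}$ for $s\le1$. If $k\ge3$ then (\ref{psi2}) and (\ref{low}) give $\int_0^t\nu\ge ct^{1/q}$ for large $t$. For a small fixed $\delta>0$, the integral over $[0,\delta t]$ is at most $\frac c2t^{1/q}$ once $t$ is large. Hence $t\,\nu(\delta t)\ge\frac c2t^{1/q}$, which proves (b).

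We now prove (c), for any $1<p<\infty$. Write the vertices as $(\xi,x)$, where $x\in\Z$ and $\xi$ is a finitely supported function from the half-integers to $A$. For a half-integer $e$, let $P_e$ be the operator that averages over the value $\xi(e)$. These are commuting projections, and
\begin{equation}\label{dl}
|A|^{-1}\triangle f(\cdot,x)=2f(\cdot,x)-P_{x+1/2}f(\cdot,x+1)-P_{x-1/2}f(\cdot,x-1).
\end{equation}
Given an interval $I=\{a,\dots,b\}\subset\Z$, put
\[
Q_I=(1-P_{a-1/2})(1-P_{b+1/2})\prod_{a<e<b}P_e,\qquad f_I(\cdot,x)=1_I(x)\,Q_If(\cdot,x).
\]

\begin{lemma}\label{l6}
The norms $\|f\|_p$ and $\|(\sum_I|f_I|^2)^{1/2}\|_p$ are equivalent.
\end{lemma}

\begin{proof}
Fix $x$. For $I\ni x$ we have $Q_I=L_aR_b$, where
\[
L_a=(1-P_{a-1/2})\prod_{a<e<x}P_e,\qquad R_b=(1-P_{b+1/2})\prod_{x<e<b}P_e.
\]
The $R_b$, $b\ge x$, are the differences of a decreasing sequence of conditional expectations, which tends strongly to zero on $\ell^p$. So $\sum R_b=1$, and by Burkholder's theorem \cite{Bu} the operators $\sum\pm R_b$ are uniformly bounded on $\ell^p$. (Finite sums act within finite sets of configurations, so the theorem for probability spaces suffices.) The same holds for the $L_a$.

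Thus for any signs $\epsilon_a$ and $\epsilon'_b$, the operator $\sum_{a,b}\epsilon_a\epsilon'_bL_aR_b$ is an involution with uniformly bounded norm. Average over the signs and use Khintchine's inequality in each index. The constants do not depend on $x$, so we can sum over $x$.
\end{proof}

Let $\triangle_I$ be the discrete Laplacian of $I$ with Dirichlet conditions. Extend functions on $I$ by zero, and put $\partial u(x)=u(x+1)-u(x)$.

\begin{lemma}\label{l7}
If $v_I$ is a function on $I$ for each interval $I$, then
\[
\Bigl\|\bigl(\sum_I|\partial\triangle_I^{-1/2}v_I|^2\bigr)^{1/2}\Bigr\|_{\ell^p(\Z)}\le C\,\Bigl\|\bigl(\sum_I|v_I|^2\bigr)^{1/2}\Bigr\|_{\ell^p(\Z)}.
\]
\end{lemma}

\begin{proof}
Choose coordinates so that $I=\{1,\dots,N-1\}$. The eigenfunctions of $\triangle_I$ are $\sin(\pi jy/N)$, with eigenvalues $4\sin^2(\pi j/2N)$. The kernel of $\partial\triangle_I^{-1/2}$ vanishes unless $0\le x\le N-1$, in which case it equals
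\[
\frac2N\sum_{j=1}^{N-1}\cos\frac{\pi j(x+\frac12)}N\,\sin\frac{\pi jy}N=\frac1{2N}\left(\cot\frac{\pi z_-}{2N}+\cot\frac{\pi z_+}{2N}\right),
\]
where $z_\pm=y\pm(x+\frac12)$. This is
\[
\frac1{\pi z_-}+O\left(\frac1{z_+}+\frac1{2N-z_+}\right).
\]
The first term is the kernel of a discrete Hilbert transform which does not depend on $I$. It is bounded on $\ell^p(\Z;\ell^2)$ by the theorems of M.~Riesz and Marcinkiewicz--Zygmund.

Split the kernel $1/z_+$ into the parts $y\le x$ and $y>x$. The first part is pointwise dominated by a fixed multiple of the Hardy--Littlewood maximal operator, and so is the adjoint of the second. The same holds for $1/(2N-z_+)$, by reflecting $I$. The maximal operator is bounded on $\ell^r(\Z;\ell^2)$ for $1<r<\infty$ \cite{FS}. Using this for $r=p$ and for the conjugate exponent finishes the proof.
\end{proof}

We have $Q_IP_e=Q_I$ if $a<e<b$, and $Q_IP_e=0$ if $e=a-\frac12$ or $e=b+\frac12$. So (\ref{dl}) gives $(\triangle f)_I=|A|\,\triangle_If_I$. The binomial series expresses $\triangle^{1/2}$ as a limit of polynomials in $\triangle$, in the operator norm of $\ell^p$. Hence
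\begin{equation}\label{half}
(\triangle^{1/2}f)_I=|A|^{1/2}\,\triangle_I^{1/2}f_I.
\end{equation}
Put
\[
g^0(\cdot,x)=P_{x+1/2}\bigl(f(\cdot,x+1)-f(\cdot,x)\bigr),\qquad g^\pm(\cdot,x)=(1-P_{x\pm1/2})f(\cdot,x).
\]
If $(\xi,x)$ and $(\xi',x+1)$ are adjacent then
\[
f(\xi',x+1)-f(\xi,x)=g^0(\xi,x)+g^-(\xi',x+1)-g^+(\xi,x).
\]
So $\|df\|_p\le C(\|g^0\|_p+\|g^+\|_p+\|g^-\|_p)$.

The function $g^0_I$ equals $\partial f_I$ for $a\le x<b$ and vanishes otherwise. The functions $g^+_I$ and $g^-_I$ equal $f_I$ at $x=b$ and at $x=a$ respectively, and vanish otherwise. Each of the three is therefore bounded by $|\partial f_I(\xi,x)|+|\partial f_I(\xi,x-1)|$. Apply Lemma \ref{l6}, then Lemma \ref{l7} for each fixed $\xi$, then (\ref{half}) and Lemma \ref{l6} again. We obtain
\begin{equation}\label{end}
\|df\|_p\le C\,\|\triangle^{1/2}f\|_p\qquad\text{for all }f\in\ell^p(\Gamma).
\end{equation}

Finally, given $g\in\ell^2\cap\ell^p$ and $\epsilon>0$, put $f=\triangle^{1/2}(\triangle+\epsilon)^{-1}g$. Then $\triangle^{1/2}f=g-\epsilon(\triangle+\epsilon)^{-1}g$ has $\ell^p$-norm at most $2\|g\|_p$, and it tends to $g$ in $\ell^2$ as $\epsilon\to0$. So $df\to d\triangle^{-1/2}g$ in $\ell^2$. Part (c) follows from (\ref{end}) and Fatou's lemma.

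\end{document}
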